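\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\real}{\mathbb{R}}
\newcommand{\rd}{\mathbb{R}^d}
\newcommand{\mq}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hb}{\mathcal{H}^{\beta}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\dint}{\,\mathrm{d}}

\begin{document}

\title{Homeomorphisms preserving $Q$ spaces and scale invariant Morrey smoothness spaces}
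\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all homeomorphisms $h$ of $\rd$ for which $f\mapsto f\circ h$ is bounded on the space $Q_\alpha(\rd)$, $0<\alpha<\min(1,d/2)$. They are the quasisymmetric maps whose inverse satisfies an $A_\infty$ condition with respect to the Hausdorff content of dimension $d-2\alpha$. Koskela, Xiao, Zhang and Zhou (2017) had found sufficient conditions and counterexamples, and Xiao and Zhou (2019) a partial converse. Our theorem assumes no regularity of $h$ and covers a scale of spaces of Triebel-Lizorkin-Morrey type. The proof turns the problem into an embedding between two sequence spaces indexed by dyadic cubes. It also removes the differentiability hypotheses from Reimann's theorem on homeomorphisms preserving $\BMO(\rd)$.
\end{abstract}

\section*{Introduction}

This paper is about changes of variables in Morrey smoothness spaces which are invariant under dilations. The best known example is the space $Q_\alpha(\rd)$, $0<\alpha<\min(1,d/2)$, of Ess\'en, Janson, Peng and Xiao \cite{EJPX}. It consists of the functions $f$ with
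\[
\|f\mid Q_\alpha(\rd)\|^2=\sup_{U}\ \ell(U)^{2\alpha-d}\int_U\int_U\frac{|f(x)-f(y)|^2}{|x-y|^{d+2\alpha}}\dint x\dint y<\infty ,
\]
where $U$ runs over all cubes. It is contained in $\BMO(\rd)$, and Yang and Yuan \cite{YY} identified it as a homogeneous Triebel-Lizorkin-type space.

For a homeomorphism $h$ of $\rd$ let $C_hf=f\circ h$. Reimann \cite{Rei} proved that $C_h$ is bounded on $\BMO(\rd)$, $d\ge2$, when $h$ is quasiconformal. On the line, Jones \cite{Jon} showed that the increasing homeomorphisms preserving $\BMO$ are the primitives of $A_\infty$ weights. Quasiconformal maps also preserve the spaces $\dot F^s_{d/s,q}(\rd)$, $0<s<1$, $q\geq 1$, see Koskela, Yang and Zhou \cite{KYZ}. The quasiconformal composition problem for $Q_\alpha(\rd)$ was raised in \cite[Problem~8.4]{EJPX}.

The closest earlier work is that of Koskela, Xiao, Zhang and Zhou \cite{KXZZ}, who discovered that quasiconformality is not enough. They proved that $C_h$ is bounded on $Q_\alpha(\rd)$ if $h$ is quasiconformal and its Jacobian satisfies an $A_1$ condition away from a closed set of self-similar Minkowski dimension less than $d-2\alpha$. Their examples show that this bound on the dimension cannot be raised. In the opposite direction, Xiao and Zhou \cite{XZ} deduced quasiconformality from boundedness under additional assumptions on $h$, and without them when $d=2$ and $\frac12<\alpha<1$. As far as we know, a condition which is both necessary and sufficient has not been found for any $d$ and $\alpha$.

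We give such a condition for all $d$ and $\alpha$. Let $\Hb$ be the Hausdorff content of dimension $\beta=d-2\alpha$. By Theorem~\ref{main}, $C_h$ is bounded on $Q_\alpha(\rd)$ if, and only if, $h$ is quasisymmetric and there are $C,\theta>0$ such that
\[
\frac{\Hb(h^{-1}(E))}{(\diam h^{-1}(B))^\beta}\le C\left(\frac{\Hb(E)}{(\diam B)^\beta}\right)^{\theta}
\]
for all balls $B$ and all $E\subset B$. For $\beta=d$ this would be the $A_\infty$ condition. The theorem holds for a scale of spaces $X^s_{p,q}(\rd)$ with $\beta=d-sp$, and the fine index $q$ plays no r\^ole. It follows that a map preserving $Q_\alpha(\rd)$ preserves $Q_{\alpha'}(\rd)$ for all $0<\alpha'<\alpha$, and that it cannot lower the Hausdorff dimension of a set of dimension greater than $d-2\alpha$.

No differentiability of $h$ is assumed; we obtain it from the boundedness of $C_h$. The same argument shows in Corollary~\ref{bmo} that every homeomorphism of $\rd$, $d\ge2$, which preserves $\BMO(\rd)$ is quasiconformal. Reimann's proof of this converse, and the later ones known to us \cite{Ast,KMS}, make additional assumptions such as differentiability almost everywhere.

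Our strategy is taken from the work of Haroske, Liu, Moura and Skrzypczak \cite{HLMS} on embeddings of generalised Morrey smoothness spaces. They use wavelets to reduce an embedding to an inequality between sequence spaces, and test it on sequences carried by nested or by widely spaced cubes. We treat $C_h$ as an embedding of this kind. The two norms now live on the same tree of cubes, and measure a cube $R$ by its side length and by $\diam h^{-1}(R)$, respectively. Composition destroys the smoothness and the cancellation of wavelets, so we analyse functions by mean oscillations and build them from atoms. Discrete norms were used to prove quasiconformal invariance in \cite{BP,KYZ}.

Section~\ref{prelim} introduces the spaces and the maps, and Section~\ref{atoms} provides the passage between functions and sequences. In Section~\ref{content} we give equivalent forms of the content condition. Section~\ref{comp} contains the main theorem, its consequences and some examples.

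\section{Preliminaries}\label{prelim}

We begin with our conventions. Balls are open and cubes have sides parallel to the axes. A cube $U$ has side length $\ell(U)$, and $cU$ is its concentric dilate. We write $\mq$ for the family of dyadic cubes $2^{-j}([0,1)^d+m)$, $j\in\mathbb Z$, $m\in\mathbb Z^d$, and reserve the letters $P,Q,R$ for them. A bounded set $A$ meets at most $2^d$ dyadic cubes of a given side length $\ell\ge\diam A$, and each of these lies in the triple of any other. The mean of $f$ over $A$ is $f_A$. The Hausdorff content is
\[
\Hb(E)=\inf\Big\{\sum_i(\diam U_i)^\beta:\ E\subset\bigcup_iU_i\Big\}.
\]
The Hardy-Littlewood maximal operator $M$ satisfies
\begin{equation}\label{FS}
\|\{Mu_i\}_i\mid L_p(\ell_q)\|\lesssim\|\{u_i\}_i\mid L_p(\ell_q)\|,\qquad 1<p<\infty,\quad 1<q\le\infty,
\end{equation}
see \cite{FS}. Constants hidden in $\lesssim$ and $\sim$ depend only on the parameters and on the constants in the hypotheses. Sums are read as suprema when $q=\infty$.

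\subsection{Scale invariant Morrey smoothness spaces}

Except in Section~\ref{content} we assume that
\begin{equation}\label{par}
0<s<1,\qquad 1<p<\frac ds,\qquad 1<q\le\infty,\qquad \beta=d-sp .
\end{equation}

\begin{definition}
\begin{enumerate}[\bfseries\upshape (i)]
\item For a sequence $a=\{a_R\}_{R\in\mq}$ let
\[
S_Pa=\Big(\sum_{R\subset P}\big(\ell(R)^{-s}|a_R|\big)^q\chi_R\Big)^{\frac1q},\qquad
\|a\mid e\|=\sup_{P\in\mq}\ell(P)^{-\frac\beta p}\,\|S_Pa\mid L_p\| .
\]
\item For $f\in L_1^{\mathrm{loc}}(\rd)$ let $\omega_R(f)=|3R|^{-1}\int_{3R}|f-f_{3R}|\dint x$. The space $X=X^s_{p,q}(\rd)$ consists of all $f$ for which the seminorm $\|f\mid X\|=\|\{\omega_R(f)\}_R\mid e\|$ is finite.
\end{enumerate}
\end{definition}

The sequence space $e$ is the homogeneous version of the space $f^{s,\varphi}_{p,q}$ in \cite{HLMS}, with $\varphi(t)=t^s$. Taking $P=R$ we see that $|a_R|\le\|a\mid e\|$. Every cube $U$ lies in some $3R$ of comparable size, so
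\begin{equation}\label{inBMO}
\frac1{|U|^2}\int_U\int_U|f(x)-f(y)|\dint x\dint y\lesssim\|f\mid X\| .
\end{equation}
If $R'\subset3R$ and $\ell(R')\ge\ell(R)/2$, then $|f_{R'}-f_{3R}|\lesssim\omega_R(f)$. Hence, if $x\in Q$ is a Lebesgue point of $f$, $Q_0\subset3Q$ and $\ell(Q_0)=\ell(Q)$, telescoping gives
\begin{equation}\label{tele}
|f(x)-f_{Q_0}|\lesssim\sum_{R:\ x\in R\subset Q}\omega_R(f).
\end{equation}

The next lemma is a variant of a description of $Q_\alpha(\rd)$ in \cite{EJPX}.

\begin{lemma}\label{Qalpha}
For $0<\alpha<\min(1,d/2)$ we have $X^\alpha_{2,2}(\rd)=Q_\alpha(\rd)$, with equivalent seminorms.
\end{lemma}

\begin{proof}
By Jensen's inequality,
\[
\ell(R)^{d-2\alpha}\omega_R(f)^2\lesssim\ell(R)^{-d-2\alpha}\int_{3R}\int_{3R}|f(x)-f(y)|^2\dint x\dint y .
\]
The sum of $\ell(R)^{-d-2\alpha}$ over all $R$ with $x,y\in3R$ is at most $C|x-y|^{-d-2\alpha}$. Summing over $R\subset P$ gives $\|f\mid X\|\lesssim\|f\mid Q_\alpha\|$.

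Conversely, let $w_i(x)=\omega_R(f)$ for $x\in R$, $\ell(R)=2^{-i}$. If $2^{-j-1}<|x-y|\le2^{-j}$, then \eqref{tele} gives $|f(x)-f(y)|\lesssim\sum_{i\ge j}(w_i(x)+w_i(y))$ almost everywhere. By Hardy's inequality the double integral over $U\times U$ is at most a constant times
\[
\int_U\sum_{2^{-j}\le2\sqrt d\,\ell(U)}2^{2j\alpha}\Big(\sum_{i\ge j}w_i\Big)^2\dint x\lesssim\int_U\sum_{2^{-i}\le2\sqrt d\,\ell(U)}2^{2i\alpha}w_i^2\dint x .
\]
The last integral is at most $C\ell(U)^{d-2\alpha}\|f\mid X\|^2$.
\end{proof}

\subsection{Quasisymmetric maps}

Throughout, $h$ is a homeomorphism of $\rd$ onto itself and $g=h^{-1}$. The map $h$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $|x-y|\le t|x-z|$ implies $|h(x)-h(y)|\le\eta(t)|h(x)-h(z)|$. We recall some classical facts, see \cite[Chapters~10, 11]{Hei}, \cite[Section~34]{Vai} and \cite[Chapter~2]{HK}.

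If $d=1$, then $h$ is quasisymmetric if, and only if, $|h(I)|\sim|h(I')|$ for adjacent intervals of equal length. If $d\ge2$, then $h$ is quasisymmetric if, and only if, it is quasiconformal, that is, $h\in W^{1,d}_{\mathrm{loc}}$ and $|\nabla h|^d\le C|\det\nabla h|$ almost everywhere. Every homeomorphism in $W^{1,d}_{\mathrm{loc}}$ is differentiable almost everywhere.

Let $h$ be quasisymmetric. Then so is $g$. With
\[
D(R)=\diam g(R),\qquad R\in\mq,
\]
the following statements hold.
\begin{enumerate}[\upshape (Q1)]
\item If $A\cap A'\ne\emptyset$ and $\diam A\le c\diam A'$, then $\diam g(A)\le C(c)\diam g(A')$. The same is true for $h$.
\item There is $n_0$ such that $D(R')\le D(R)/2$ whenever $R'\subset R$ and $\ell(R')\le2^{-n_0}\ell(R)$.
\item $|g(R)|\sim D(R)^d$.
\end{enumerate}

\section{Atoms and sequence spaces}\label{atoms}

\begin{definition}
Let $c\ge3$. A function $\psi_R:\rd\to[0,1]$ is a $c$-atom near $R\in\mq$ if it vanishes outside $cR$ and has Lipschitz constant at most $1/\ell(R)$.
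\end{definition}

The synthesis of atoms is standard. We prove the version we need, since the following lemma will be used again later.

\begin{lemma}\label{hardy}
Let $P\in\mq$ and let $u_i\ge0$, $i\in\mathbb Z$, be measurable functions. Assume that
\[
0\le b_Q\le\sum_i\min(1,2^{i-j})\,(u_i)_{3Q}\qquad\text{for all } Q\subset P,\quad \ell(Q)=2^{-j}.
\]
Then $\|S_Pb\mid L_p\|\lesssim\|\{2^{is}u_i\}_i\mid L_p(\ell_q)\|$.
\end{lemma}

\begin{proof}
On $Q$ we have $2^{js}b_Q\lesssim\sum_i2^{(j-i)s}\min(1,2^{i-j})M(2^{is}u_i)$. Since $0<s<1$, this is a convolution in $i$ with a summable sequence. Apply Young's inequality in $\ell_q$, and then \eqref{FS}.
\end{proof}

\begin{proposition}\label{synth}
If $f=\sum_Ra_R\psi_R$ is a finite combination of $c$-atoms, then $\|f\mid X\|\lesssim\|a\mid e\|$.
\end{proposition}

\begin{proof}
Let $\|a\mid e\|=1$ and fix $P$. The terms with $\ell(R)>\ell(P)$ add up to a function $f'$ with Lipschitz constant at most $C/\ell(P)$, because $|a_R|\le1$. Thus $\omega_Q(f')\lesssim\ell(Q)/\ell(P)$. This contributes at most $C\ell(P)^{-s}\chi_P$ to $S_P$, as required.

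Among the other terms only those with $cR\cap3P\ne\emptyset$ matter. These cubes $R$ lie in a bounded number of dyadic cubes of side length $\ell(P)$. Summing over those of side length $2^{-i}$, put
\[
v_i=\sum|a_R|\chi_R,\qquad u_i=\sum|a_R|\chi_{(c+6)R}\lesssim Mv_i .
\]
If $\ell(R)=2^{-i}$ and $\ell(Q)=2^{-j}$, then $\omega_Q(\psi_R)\lesssim\min(1,2^{i-j})(\chi_{(c+6)R})_{3Q}$. For $i\ge j$ this follows from the size of $\psi_R$, and for $i<j$ from its Lipschitz bound. By Lemma~\ref{hardy} and \eqref{FS}, the contribution of these terms to $\|S_P\mid L_p\|$ is at most $C\|\{2^{is}v_i\}_i\mid L_p(\ell_q)\|\lesssim\ell(P)^{\beta/p}$.
\end{proof}

Let $\mathbf 1_{\cG}$ be the indicator sequence of a finite family $\cG\subset\mq$. At each point the sum defining $S_P\mathbf 1_\cG$ is comparable to its largest term. Therefore, for every $q$,
\begin{equation}\label{indic}
\|\mathbf 1_\cG\mid e\|^p\lesssim\sup_{Q\in\mq}\ \ell(Q)^{-\beta}\sum_{R\in\cG,\ R\subset Q}\ell(R)^\beta .
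\end{equation}

All our necessary conditions will be drawn from the hypothesis
\begin{equation}\label{hyp}
\|f\circ h\mid X\|\le K\,\|f\mid X\|\quad\text{for all Lipschitz $f$ with compact support.}
\end{equation}
The next result converts it into an inequality for sequences. Here $h$ is an arbitrary homeomorphism.

\begin{proposition}\label{test}
Assume \eqref{hyp}. Let $\cG\subset\mq$ be finite, let $\psi_R$, $R\in\cG$, be $c$-atoms, and let $a$ be a non-negative sequence supported on $\cG$. Let $P\in\mq$ and $r_R>0$ satisfy
\[
|P\cap\{\psi_R\circ h\ne0\}|\le r_R^d\le|P|/2,\qquad R\in\cG .
\]
Then
\[
\int_P\max_{R\in\cG}\ (r_R^{-s}a_R)^p\,\chi_{\{\psi_R\circ h=1\}}\dint x\lesssim\ell(P)^\beta\,\|a\mid e\|^p .
\]
\end{proposition}

\begin{proof}
For a choice of signs $\sigma=\{\sigma_R\}$ let $f_\sigma=\sum_R\sigma_Ra_R\psi_R$. Let $b_Q$ be the average of $\omega_Q(f_\sigma\circ h)$ over all $\sigma$. Proposition~\ref{synth}, \eqref{hyp} and the triangle inequality give $\|b\mid e\|\lesssim\|a\mid e\|$. The average of $\sigma_Rf_\sigma$ is $a_R\psi_R$, and $\omega_Q$ is a seminorm. Hence $a_R\,\omega_Q(\psi_R\circ h)\le b_Q$ for all $Q$ and $R$.

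Let $x\in P$ and $\psi_R(h(x))=1$. Let $Q$ be the smallest dyadic cube containing $x$ with $|Q|\ge2r_R^d$. Then $Q\subset P$, $\ell(Q)\lesssim r_R$, and the continuous function $\psi_R\circ h$ has mean at most $\frac12$ over $Q$. By \eqref{tele},
\[
a_R\lesssim\sum_{x\in Q'\subset Q}b_{Q'}\le S_Pb(x)\sum_{x\in Q'\subset Q}\ell(Q')^s\lesssim r_R^s\,S_Pb(x).
\]
Take the maximum over $R$ and integrate the $p$-th power.
\end{proof}

\section{Distortion of Hausdorff content}\label{content}

In this section $0<\beta\le d$ and $g$ is quasisymmetric. For $P,R\in\mq$ and $t>0$ put
\[
\varrho(R)=\frac{D(R)}{\ell(R)},\qquad \cF_t(P)=\{R\subset P:\ \varrho(R)>t\varrho(P)\}.
\]
Let $\cF^n_t(P)$ consist of those $R\in\cF_t(P)$ with $\ell(R)\ge2^{-n}\ell(P)$. Note that $\varrho(R)\le2\varrho(\widehat R)$, where $\widehat R$ is the parent of $R$.

\subsection{Some preparation}

Let $\cF$ be a family of dyadic subcubes of $P$. A family $\cC\subset\mq$ \emph{dominates} $\cF$ if each cube of $\cF$ is contained in a cube of $\cC$. Taking infima over all such $\cC$, we define
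\[
\Lambda(\cF)=\inf\sum_{Q\in\cC}\ell(Q)^\beta,\qquad \Lambda_g(\cF)=\inf\sum_{Q\in\cC}D(Q)^\beta .
\]
It suffices to use \emph{reduced} families $\cC$, that is, families of pairwise disjoint subcubes of $P$. If $t\ge1$ and a reduced family $\cC$ dominates $\cF_t(P)$, then
\begin{equation}\label{red}
\varrho(Q)\le2t\varrho(P),\qquad Q\in\cC .
\end{equation}
Indeed, if $Q\neq P$, then $\widehat Q$ lies in no cube of $\cC$, so $\widehat Q\notin\cF_t(P)$.

Part (iii) below is an ordered form of Melnikov's covering lemma, cf.\ \cite{OV}.

\begin{lemma}\label{cover}
Let $\cF$ be a family of dyadic subcubes of $P$, with union $E$.
\begin{enumerate}[\bfseries\upshape (i)]
\item $\Lambda_g(\cF)\sim\Hb(g(E))$.
\item $\Lambda_g(\cF)$ is the supremum of $\Lambda_g(\cF')$ over the finite subfamilies $\cF'\subset\cF$.
\item If $\cF=\{R_1,\dots,R_N\}$, then there is $\cG\subset\cF$ such that, for all $Q\in\mq$ and all initial segments $\cF'=\{R_1,\dots,R_n\}$,
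\[
\sum_{R\in\cG,\ R\subset Q}D(R)^\beta\le2D(Q)^\beta,\qquad \Lambda_g(\cF')\le\sum_{R\in\cG\cap\cF'}D(R)^\beta .
\]
\end{enumerate}
The same holds with $\Lambda$, $\ell$ and the identity in place of $\Lambda_g$, $D$ and $g$.
\end{lemma}

\begin{proof}
(i) Clearly $\Hb(g(E))\le\Lambda_g(\cF)$. Let balls $U_i$ cover $g(E)$. Each $h(U_i)$ is covered by at most $2^d$ dyadic cubes which meet it and have comparable diameter. By (Q1) we obtain a family $\cC$ covering $E$ with $\sum_{Q\in\cC}D(Q)^\beta\lesssim\sum_i(\diam U_i)^\beta$. A maximal cube $R$ of $\cF$ which lies in no cube of $\cC$ is a union of cubes of $\cC$. For such $R$, (Q3) gives
\[
D(R)^d\lesssim\sum_{Q\in\cC,\ Q\subset R}D(Q)^d\le\Big(\sum_{Q\in\cC,\ Q\subset R}D(Q)^\beta\Big)^{d/\beta}.
\]
These cubes $R$ are disjoint. Adding them to $\cC$ gives a dominating family, and increases the sum by a bounded factor.

(ii) Enumerate $\cF$. Choose reduced families $\cC_n$ which dominate the first $n$ cubes and attain the infimum up to $1/n$. Along a diagonal subsequence, each cube eventually belongs to all $\cC_n$ or to none. The cubes of the first kind dominate $\cF$, because each $R\in\cF$ has only finitely many ancestors in $P$. Now use Fatou's lemma.

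(iii) We inspect $R_1,\dots,R_N$ in turn. Call $Q\subset P$ saturated if the cubes $R\subset Q$ selected so far satisfy $\sum D(R)^\beta\ge D(Q)^\beta$. Select $R_n$ unless it lies in a saturated cube. A selection increases only the sums of unsaturated cubes $Q$, and by at most $D(Q)^\beta$. This proves the first inequality. After step $n$ the maximal saturated cubes are disjoint and dominate $\{R_1,\dots,R_n\}$, which proves the second.

The last assertion is the case where $g$ is the identity.
\end{proof}

\subsection{Equivalent conditions}

\begin{theorem}\label{equiv}
Let $g$ be quasisymmetric and $0<\beta\le d$. The following conditions are equivalent.
\begin{enumerate}[\bfseries\upshape (A)]
\item There are $C,\theta>0$ such that, for all balls $B$ and all $E\subset B$,
\begin{equation}\label{condA}
\frac{\Hb(g(E))}{(\diam g(B))^\beta}\le C\left(\frac{\Hb(E)}{(\diam B)^\beta}\right)^\theta .
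\end{equation}
\item There is $C$ such that $\sum_{R\in\cG}D(R)^\beta\le CD(P)^\beta$ for all $P$ and all finite families $\cG$ of dyadic subcubes of $P$ with
\begin{equation}\label{pack}
\sum_{R\in\cG,\ R\subset Q}\ell(R)^\beta\le2\ell(Q)^\beta,\qquad Q\in\mq .
\end{equation}
\item There is $C$ such that $\int_0^\infty\Lambda(\cF_t(P))\,t^{\beta-1}\dint t\le C\ell(P)^\beta$ for all $P$.
\item There are $C,\varepsilon>0$ such that $\Lambda(\cF_t(P))\le Ct^{-\beta-\varepsilon}\ell(P)^\beta$ for all $P$ and $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use throughout that $\Lambda(\cF_t(P))\le\ell(P)^\beta$.

\emph{Step 1.} For a finite family $\cG$ of subcubes of $P$ we have
\begin{equation}\label{layer}
\sum_{R\in\cG}D(R)^\beta=\beta\varrho(P)^\beta\int_0^\infty\Big(\sum_{R\in\cG\cap\cF_t(P)}\ell(R)^\beta\Big)t^{\beta-1}\dint t .
\end{equation}
Under \eqref{pack} the inner sum is at most $2\Lambda(\cF_t(P))$. Thus (C) implies (B).

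Assume (B). Order the subcubes of $P$ of side length at least $2^{-n}\ell(P)$ by decreasing $\varrho$. Each $\cF^n_t(P)$ is then an initial segment. Lemma~\ref{cover}(iii) gives a family $\cG$ with \eqref{pack} for which the inner sum in \eqref{layer} is at least $\Lambda(\cF_t^n(P))$. Letting $n\to\infty$ and using Lemma~\ref{cover}(ii), we obtain (C).

\emph{Step 2.} Clearly (D) implies (C). Assume (C), and choose $T>1$ with $C<2^{-\beta-2}\log T$. For each $P$ there are then $t\in[1,T]$ and a reduced family $\cC$ dominating $\cF_t(P)$ such that
\[
\sum_{Q\in\cC}\ell(Q)^\beta\le2^{-\beta-2}t^{-\beta}\ell(P)^\beta .
\]
Define $\varepsilon$ by $(2T)^\varepsilon=2$. For $\tau_0\ge T$ let $A$ be the supremum of $\tau^{\beta+\varepsilon}\Lambda(\cF_\tau(P))\ell(P)^{-\beta}$ over all $P$ and $0<\tau\le\tau_0$. It is finite. If $T\le\tau\le\tau_0$, then by \eqref{red} every cube of $\cF_\tau(P)$ belongs to $\cF_{\tau/(2t)}(Q)$ for some $Q\in\cC$. Hence
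\[
\Lambda(\cF_\tau(P))\le A\Big(\frac{2t}\tau\Big)^{\beta+\varepsilon}\sum_{Q\in\cC}\ell(Q)^\beta\le\frac A2\,\tau^{-\beta-\varepsilon}\ell(P)^\beta .
\]
So $A\le\max(T^{\beta+\varepsilon},A/2)$, that is, $A\le T^{\beta+\varepsilon}$ for every $\tau_0$. This is (D).

\emph{Step 3.} We show that (D) implies (A). A ball is covered by at most $2^d$ dyadic cubes of comparable size. By (Q1) it suffices to prove that $\Hb(g(E))\lesssim\tau^\theta D(P)^\beta$ if $E\subset P$, $\Hb(E)<\tau\ell(P)^\beta$ and $0<\tau\le1$.

Cover $E$ by dyadic cubes $R_i\subset P$ with $\sum_i\ell(R_i)^\beta\lesssim\tau\ell(P)^\beta$, and let $t\ge1$. The cubes $R_i\notin\cF_t(P)$ satisfy $\sum D(R_i)^\beta\lesssim t^\beta\tau D(P)^\beta$. The others are accounted for by \eqref{red} and (D), which give
\[
\Lambda_g(\cF_t(P))\le(2t\varrho(P))^\beta\Lambda(\cF_t(P))\lesssim t^{-\varepsilon}D(P)^\beta .
\]
The choice $t=\tau^{-1/(\beta+\varepsilon)}$ yields the claim with $\theta=\varepsilon/(\beta+\varepsilon)$.

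\emph{Step 4.} Assume (A). We first prove that
\begin{equation}\label{decay}
\Lambda_g(\cF_t(P))\le C_1t^{-\beta\theta}D(P)^\beta .
\end{equation}
Let $\cF\subset\cF_t(P)$ be finite, take $\cG\subset\cF$ from Lemma~\ref{cover}(iii), and let $E$ be the union of $\cG$. Then
\[
\Hb(E)\lesssim\sum_{R\in\cG}\ell(R)^\beta\le(t\varrho(P))^{-\beta}\sum_{R\in\cG}D(R)^\beta\le2t^{-\beta}\ell(P)^\beta .
\]
By both inequalities of Lemma~\ref{cover}(iii), by Lemma~\ref{cover}(i) and by (A),
\[
\Lambda_g(\cF)\le\sum_{R\in\cG}D(R)^\beta\le2\Lambda_g(\cG)\lesssim\Hb(g(E))\lesssim t^{-\beta\theta}D(P)^\beta .
\]
Lemma~\ref{cover}(ii) now gives \eqref{decay}.

Let $A_n$ be the supremum of $t^\beta\Lambda(\cF^n_t(P))\ell(P)^{-\beta}$ over all $P$ and $t>0$. It is finite, since $\cF^n_t(P)$ is empty for $t\ge2^n$. Let $\cC$ be a reduced family dominating $\cF_t(P)$. Each cube of $\cF^n_t(P)$ belongs to $\cF^n_{t\varrho(P)/\varrho(Q)}(Q)$ for some $Q\in\cC$. Therefore
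\[
\Lambda(\cF^n_t(P))\le A_n\sum_{Q\in\cC}\Big(\frac{\varrho(Q)}{t\varrho(P)}\Big)^\beta\ell(Q)^\beta=A_n(t\varrho(P))^{-\beta}\sum_{Q\in\cC}D(Q)^\beta .
\]
Taking the infimum over $\cC$ and using \eqref{decay}, we get
\begin{equation}\label{absorb}
t^\beta\Lambda(\cF^n_t(P))\,\ell(P)^{-\beta}\le C_1A_nt^{-\beta\theta}.
\end{equation}
Choose $T$ with $C_1T^{-\beta\theta}=\frac12$. Then $A_n\le\max(T^\beta,A_n/2)$, so $A_n\le T^\beta$. Letting $n\to\infty$ in \eqref{absorb} gives (D) with $\varepsilon=\beta\theta$.
\end{proof}

\begin{corollary}\label{mono}
If a quasisymmetric map $g$ satisfies \eqref{condA} for some $\beta$, then it does so for every $\beta'\in[\beta,d]$. In particular, $g$ maps Lebesgue null sets to Lebesgue null sets.
\end{corollary}

\begin{proof}
We have $\sum\ell(Q)^{\beta'}\le(\sum\ell(Q)^\beta)^{\beta'/\beta}$, so (D) passes from $\beta$ to $\beta'$. For the last assertion take $\beta'=d$ in \eqref{condA}.
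\end{proof}

\begin{remark}
Let $\mu(E)=|g(E)|$ and let $M_P\mu(y)$ be the supremum of $\mu(R)/|R|$ over $y\in R\subset P$. By (Q3) and Lemma~\ref{cover}(i), condition (C) is the bound
\[
\int_P(M_P\mu)^{\beta/d}\dint\Hb\lesssim\mu(P)^{\beta/d}
\]
for a Choquet integral. For $\beta=d$ this is the Fujii-Wilson form of $A_\infty$. Condition (B) says that $g$ preserves Carleson packing conditions of dimension $\beta$. For $\beta=d=1$ a condition of this type describes the rearrangements of the Haar system which preserve dyadic $\BMO$, see M\"uller \cite{Mul}.
\end{remark}

\section{Composition operators}\label{comp}

We return to the assumptions \eqref{par}.

\subsection{Necessity of quasisymmetry}

\begin{theorem}\label{qs}
Every homeomorphism $h$ of $\rd$ which satisfies \eqref{hyp} is quasisymmetric.
\end{theorem}

\begin{proof}
For a cube $U$ consider the probability measure $\nu_U(A)=|U\cap g(A)|/|U|$.

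\emph{Step 1.} We test on nested cubes to prove that, for $y\in\rd$, $r>0$ and $L\ge2$,
\begin{equation}\label{log}
\nu_U\big(B(y,r)\big)\ \nu_U\big(\rd\setminus B(y,Lr)\big)\lesssim\frac1{\log L}.
\end{equation}
We may assume $L\ge8$. The function $\psi_j(z)=\min\big(1,(2-2^j|z-y|)_+\big)$ is a $5$-atom near the dyadic cube of side length $2^{-j}$ containing $y$. Let $f$ be the sum of the $\psi_j$ with $r\le2^{-j}\le Lr/2$. Then $\|f\mid X\|\lesssim1$ by Proposition~\ref{synth} and \eqref{indic}. Moreover, $f\ge\log_2L-2$ on $B(y,r)$ and $f=0$ outside $B(y,Lr)$. Applying \eqref{inBMO} to $f\circ h$ gives \eqref{log}.

This settles the case $d=1$. Let $I_1,I_2,I_3$ be consecutive intervals of equal length, in either order, and let $U$ be their union. Let $y$ be the image of the common endpoint of $I_1$ and $I_2$, and let $r=2|h(I_1)|$. If $|h(I_2)|=Lr$ with $L\ge2$, both factors in \eqref{log} are at least $\frac13$, so $L\lesssim1$. From now on let $d\ge2$.

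\emph{Step 2.} For $Q\in\mq$ put
\[
\kappa_Q=\inf\big\{r>0:\ \nu_Q(B(y,r))>\tfrac12\ \text{for some } y\big\}.
\]
Since $g$ is continuous, $0<\kappa_Q\le\diam h(Q)$. We test on disjoint cubes to prove that
\begin{equation}\label{vol}
\kappa_Q^d\lesssim|h(Q)| .
\end{equation}
Write $\nu=\nu_Q$ and $\kappa=\kappa_Q$. Every ball of radius $\kappa/2$ has $\nu$-measure at most $\frac12$, so \eqref{log} gives
\begin{equation}\label{small}
\nu(B(y,r))\lesssim\frac1{\log(\kappa/2r)},\qquad 0<r\le\kappa/4 .
\end{equation}

Let $T$ be large, let $t=T\kappa^{-d}$, and let $\Omega$ be the open set of all $y$ with $\nu(B(y,r))>tr^d$ for some $r$. Such radii are less than $T^{-1/d}\kappa$. For each $y\in\Omega$ choose one which exceeds half of their supremum. The $5r$-covering theorem gives disjoint balls $B_i=B(y_i,r_i)$ with
\[
\Omega\subset\bigcup_i5B_i,\qquad \nu(B_i)>tr_i^d,\qquad \nu(\lambda B_i)\le t(\lambda r_i)^d\quad\text{for }\lambda\ge2 .
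\]
In particular $\nu(\Omega)\le5^d\sum_i\nu(B_i)$. We estimate an arbitrary finite part of this sum.

Let $R_i\subset B_i$ be the dyadic cube containing $y_i$ with $r_i/2\le\diam R_i<r_i$. The function $\psi_{R_i}(z)=\min\big(1,(2-|z-y_i|/r_i)_+\big)$ is a $c$-atom near $R_i$, with $c=1+8\sqrt d$. Put
\[
a_{R_i}=(t^{1/d}r_i)^s,\qquad r_{R_i}=2t^{1/d}r_i\,\ell(Q).
\]
Then $|Q\cap g(2B_i)|\le r_{R_i}^d\le2^d\nu(B_i)|Q|$. By \eqref{small} the last term is at most $|Q|/2$ for large $T$. Proposition~\ref{test}, applied on $Q$, gives
\[
\sum_i\nu(B_i)\lesssim\|a\mid e\|^p .
\]

The cubes $R_i$ are disjoint, and so are the balls $B_i$. Hence, for every $P$,
\[
\|S_Pa\mid L_p\|^p\sim t^{\frac{sp}d}\sum_{R_i\subset P}r_i^d\lesssim t^{\frac{sp}d}\min\Big(|P|,\frac{\nu(cP)}t\Big).
\]
The minimum is at most $|P|^{\beta/d}(\nu(cP)/t)^{sp/d}$, and it is at most $1/t$. Thus
\[
\ell(P)^{-\beta}\|S_Pa\mid L_p\|^p\lesssim\min\Big(\nu(cP)^{\frac{sp}d},\ (t|P|)^{-\frac\beta d}\Big).
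\]
If $|P|\le T^{-1/2}\kappa^d$, the first entry is at most $C(\log T)^{-sp/d}$ by \eqref{small}. Otherwise the second is at most $T^{-\beta/(2d)}$. So we can fix $T$, independent of $Q$, such that $\nu(\Omega)\le\frac12$.

For $y\notin\Omega$ we have $\nu(B(y,r))\le tr^d$ for all $r$. Covering $h(Q)\setminus\Omega$ by cubes, we conclude that $\frac12\le\nu(h(Q)\setminus\Omega)\lesssim t|h(Q)|$. This is \eqref{vol}.

\emph{Step 3.} We deduce quasiconformality from \eqref{log} and \eqref{vol} alone. Choose $y_Q$ with $\nu_Q(B(y_Q,2\kappa_Q))>\frac12$. Let $Q'\subset3Q$ and $\ell(Q')=\ell(Q)$. The balls $B(y_Q,2\kappa_Q)$ and $B(y_{Q'},2\kappa_{Q'})$ both have $\nu_{3Q}$-measure greater than $3^{-d}/2$. By \eqref{log} the second one meets $B(y_Q,2L\kappa_Q)$, for a fixed large $L$. Hence \eqref{vol} gives
\[
|y_Q-y_{Q'}|\le2L\kappa_Q+2\kappa_{Q'}\lesssim|h(3Q)|^{1/d}.
\]

Let $\{\phi_Q:\ell(Q)=2^{-j}\}$ be a smooth partition of unity with $\operatorname{supp}\phi_Q\subset2Q$ and $|\nabla\phi_Q|\lesssim2^j$. Put $h_j=\sum_Qy_Q\phi_Q$. Since $\dist(y_Q,h(Q))\le2\diam h(Q)$, we have $h_j\to h$ locally uniformly. On $Q$ we have $\nabla h_j=\sum_{Q'}(y_{Q'}-y_Q)\otimes\nabla\phi_{Q'}$, so
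\[
\int_Q|\nabla h_j|^d\dint x\lesssim|h(3Q)| .
\]
The sets $h(3Q)$ have bounded overlap because $h$ is injective. Thus $\int_B|\nabla h_j|^d\dint x\lesssim|h(2B)|$ for each ball $B$ and all large $j$. By weak compactness, $h\in W^{1,d}_{\mathrm{loc}}$ and
\[
\int_B|\nabla h|^d\dint x\lesssim|h(2B)| .
\]
Let $x$ be a Lebesgue point of $|\nabla h|^d$ at which $h$ is differentiable; almost every point is of this kind. Dividing by $|B|$ and letting $B$ shrink to its centre $x$, we obtain $|\nabla h(x)|^d\lesssim|\det\nabla h(x)|$. So $h$ is quasiconformal.
\end{proof}

\begin{corollary}\label{bmo}
Let $d\ge2$ and let $h$ be a homeomorphism of $\rd$ with $\|f\circ h\mid\BMO\|\le K\|f\mid\BMO\|$ for all Borel functions $f\in\BMO(\rd)$. Then $h$ is quasiconformal.
\end{corollary}

\begin{proof}
The test functions of Step~1 are uniformly bounded in $\BMO$ by \eqref{inBMO}, so \eqref{log} holds. In view of Step~3 it remains to prove \eqref{vol}.

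Cover $B(y_Q,2\kappa)$ by a bounded number of balls of radius $\kappa/4$. One of them, say $B(z,\kappa/4)$, has $\nu$-measure bounded below. Let $A$ be its intersection with the image of the interior of $Q$. Then $A$ is open and $\nu(A)\gtrsim1$. By the theorem of Coifman and Rochberg \cite{CR}, $f=\log M\chi_A$ has $\BMO$ seminorm at most $C(d)$. It vanishes on $A$. Outside $B(z,\kappa/2)$, on a set of $\nu$-measure at least $\frac12$, we have $f\le\log(C|h(Q)|\kappa^{-d})$. The bound for the oscillation of $f\circ h$ on $Q$ gives \eqref{vol}.
\end{proof}

\subsection{The characterisation}

\begin{theorem}\label{main}
Let $d\ge1$, let $s,p,q,\beta$ satisfy \eqref{par}, and let $h$ be a homeomorphism of $\rd$. The following statements are equivalent.
\begin{enumerate}[\bfseries\upshape (i)]
\item There is $K$ such that $f\circ h\in X^s_{p,q}(\rd)$ and $\|f\circ h\mid X\|\le K\|f\mid X\|$ for all Borel functions $f\in X^s_{p,q}(\rd)$.
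\item The same estimate holds for all Lipschitz functions with compact support.
\item $h$ is quasisymmetric and $g=h^{-1}$ satisfies \eqref{condA}.
\end{enumerate}
In particular, for $0<\alpha<\min(1,d/2)$ the operator $C_h$ is bounded on $Q_\alpha(\rd)$ if, and only if, {\upshape(iii)}\ holds with $\beta=d-2\alpha$.
\end{theorem}

\begin{proof}
Clearly (i) implies (ii), and the last assertion follows from Lemma~\ref{Qalpha}.

\emph{Step 1.} Assume (ii). By Theorem~\ref{qs}, $h$ is quasisymmetric. We verify condition (B) of Theorem~\ref{equiv}. Let $\cG$ be a finite family of subcubes of $P$ with \eqref{pack}. Then $\|\mathbf 1_\cG\mid e\|\lesssim1$ by \eqref{indic}.

Take the $3$-atoms $\psi_R=(1-\dist(\cdot,R)/\ell(R))_+$. By (Q1) we can choose $r_R=C'D(R)$ with $|g(3R)|\le r_R^d$. Cover $g(P)$ by at most $2^d$ dyadic cubes $P'$ with $\ell(P')\sim D(P)$ and $|P'|\ge2(C'D(P))^d$. Proposition~\ref{test}, applied on each $P'$, gives
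\[
\int_{\rd}\max_{R\in\cG}\ D(R)^{-sp}\chi_{g(R)}\dint x\lesssim D(P)^\beta .
\]
By (Q2) the maximum is comparable to the sum. By (Q3) the left-hand side is therefore comparable to $\sum_{R\in\cG}D(R)^\beta$. This proves (B), and hence (iii).

\emph{Step 2.} Assume (iii), so that condition (D) holds. We prove the embedding of sequence spaces
\begin{equation}\label{emb}
\Big\|\Big(\sum_{R\subset P}\big(D(R)^{-s}|a_R|\big)^q\chi_{g(R)}\Big)^{\frac1q}\ \Big|\ L_p\Big\|\lesssim D(P)^{\frac\beta p}\,\|a\mid e\|,\qquad P\in\mq .
\end{equation}
By monotone convergence we may assume that $a$ has finite support. For $k\in\mathbb Z$ put
\[
\cR_k=\cF_{2^k}(P)\setminus\cF_{2^{k+1}}(P),\qquad G_k=\Big(\sum_{R\in\cR_k}\big(\ell(R)^{-s}|a_R|\big)^q\chi_R\Big)^{\frac1q}.
\]
The function on the left of \eqref{emb} is at most $\sum_k(2^k\varrho(P))^{-s}\,G_k\circ h$.

Let $\tau>0$. The set $\{G_k>\tau\}$ is a disjoint union of cubes from $\cR_k$. Indeed, if $G_k(y)>\tau$ and $R$ is the smallest cube of $\cR_k$ with $y\in R$ and $a_R\ne0$, then $G_k\ge G_k(y)$ on $R$. Each $R\in\cR_k$ satisfies $|g(R)|\lesssim(2^k\varrho(P))^d|R|$. Comparing distribution functions, we get
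\[
\|G_k\circ h\mid L_p\|^p\lesssim(2^k\varrho(P))^d\,\|G_k\mid L_p\|^p .
\]
If a reduced family $\cC$ dominates $\cF_{2^k}(P)$, then $G_k\le S_Qa$ on each $Q\in\cC$, and $G_k=0$ outside these cubes. So $\|G_k\mid L_p\|^p\le\Lambda(\cF_{2^k}(P))\|a\mid e\|^p$. Now (D) gives
\begin{align*}
\big\|(2^k\varrho(P))^{-s}\,G_k\circ h\mid L_p\big\|^p&\lesssim(2^k\varrho(P))^\beta\,\Lambda(\cF_{2^k}(P))\,\|a\mid e\|^p\\
&\lesssim\min(2^{k\beta},2^{-k\varepsilon})\,D(P)^\beta\,\|a\mid e\|^p .
\end{align*}
Summing the $p$-th roots over $k$ proves \eqref{emb}.

\emph{Step 3.} We deduce (i). Let $f\in X$ and $a_R=\omega_R(f)$. By Corollary~\ref{mono}, $h(x)$ is a Lebesgue point of $f$ for almost every $x$.

Let $Q\in\mq$. Consider the dyadic cubes meeting $h(3Q)$ whose side length $\ell$ satisfies $\ell/2<\diam h(3Q)\le\ell$, and fix one of them, $R_0$. By (Q1) each of them has $D(R)\le2^{n_1}\ell(Q)$, with $n_1$ independent of $Q$. So \eqref{tele} gives
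\begin{equation}\label{point}
|f(h(x))-f_{R_0}|\lesssim\sum_{R:\ D(R)\le2^{n_1}\ell(Q)}a_R\,\chi_{g(R)}(x)\qquad\text{for almost all } x\in3Q .
\end{equation}

Fix $P'\in\mq$. Let $\cR$ be the family of all $R$ with $g(R)\cap3P'\ne\emptyset$ and $D(R)\le2^{n_1}\ell(P')$. By (Q1) for $h$, these cubes meet $h(3P')$ and satisfy $\ell(R)\lesssim\diam h(3P')$. By (Q1) for $g$, the family $\cR$ is therefore dominated by at most $2^d$ cubes $P$ with $D(P)\lesssim\ell(P')$.

Let $u_i$ be the sum of $a_R\chi_{g(R)}$ over all $R\in\cR$ with $2^{-i-1}<2^{-n_1}D(R)\le2^{-i}$. By (Q2) a bounded number of terms of this sum are non-zero at each point. Hence \eqref{emb} gives
\[
\|\{2^{is}u_i\}_i\mid L_p(\ell_q)\|\lesssim\ell(P')^{\frac\beta p}\,\|f\mid X\| .
\]
Together with \eqref{point} this shows that $f\circ h$ is locally integrable. Moreover, for $Q\subset P'$ with $\ell(Q)=2^{-j}$, \eqref{point} yields
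\[
\omega_Q(f\circ h)\lesssim\sum_{i\ge j}(u_i)_{3Q}.
\]
Lemma~\ref{hardy} now gives $\|S_{P'}\{\omega_Q(f\circ h)\}_Q\mid L_p\|\lesssim\ell(P')^{\beta/p}\|f\mid X\|$, which is (i).
\end{proof}

\subsection{Some consequences and examples}

\begin{corollary}
Let $C_h$ be bounded on $X^s_{p,q}(\rd)$.
\begin{enumerate}[\bfseries\upshape (i)]
\item Then $C_h$ is bounded on $X^{s'}_{p',q'}(\rd)$ for all $s',p',q'$ as in \eqref{par} with $s'p'\le sp$.
\item Every $E\subset\rd$ satisfies $\dim_H E\le\max(d-sp,\ \dim_Hh(E))$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{main} and Corollary~\ref{mono}, \eqref{condA} holds for every $\beta'\in[d-sp,d]$. This gives (i). It also shows that $\mathcal H^{\beta'}(h(E))=0$ implies $\mathcal H^{\beta'}(E)=0$, which gives (ii).
\end{proof}

\begin{example}
Let $h$ be quasiconformal with $|\det\nabla h|\in A_1$. Then $\varrho(R)\lesssim\varrho(P)$ for $R\subset P$, so $\cF_t(P)$ is empty for large $t$. Hence $C_h$ is bounded on all spaces $X^s_{p,q}(\rd)$. For $Q_\alpha(\rd)$ this is contained in \cite{KXZZ}.
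\end{example}

\begin{example}
Let $d=1$, let $\Gamma$ be the middle third Cantor set, $\Sigma=\bigcup_{n\ge0}3^n\Gamma$ and $\sigma=\log2/\log3$. For $0<\gamma<1-\sigma$ put $g(y)=\int_0^y\dist(z,\Sigma)^{-\gamma}\dint z$. For every interval $I$ and $r\le|I|$, the part of $I$ within distance $r$ of $\Sigma$ is covered by $C(|I|/r)^\sigma$ intervals of length $r$. It follows that
\[
|g(I)|\sim|I|\,\big(|I|+\dist(I,\Sigma)\big)^{-\gamma},
\]
so $g$ is quasisymmetric.

For large $t$ the cubes of $\cF_t(P)$ lie within distance $Ct^{-1/\gamma}\ell(P)$ of $\Sigma$. Hence $\Lambda(\cF_t(P))\lesssim t^{-(\beta-\sigma)/\gamma}\ell(P)^\beta$, and (D) holds for $\beta>\sigma'=\sigma/(1-\gamma)$. On the other hand, $|g(y)-g(y')|\sim|y-y'|^{1-\gamma}$ on $\Gamma$. So $\mathcal H^{\sigma'}(g(\Gamma))>0=\mathcal H^{\sigma'}(\Gamma)$, and \eqref{condA} fails for $\beta=\sigma'$. By Corollary~\ref{mono}, $C_h$ is bounded on $Q_\alpha(\real)$ if, and only if,
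\[
2\alpha<1-\frac\sigma{1-\gamma}.
\]
On each interval $J$ the map $h$ has Lipschitz constant at most $C|h(J)|/|J|$, so $h$ itself satisfies \eqref{condA} with $\theta=1$. Thus $C_{h^{-1}}$ is bounded on $Q_\alpha(\real)$ for all $0<\alpha<\frac12$. In contrast to $\BMO$, the admissible maps do not form a group.
\end{example}

\begin{example}
Large scales matter as well, as was first seen in \cite{KXZZ}. Let $0<\gamma<1$ and put $g(y)=m+(4|y-m|)^{-\gamma}(y-m)$ for $|y-m|<\frac14$, $m\in\mathbb Z^d$, and $g(y)=y$ elsewhere. This map is quasisymmetric.

Let $E$ be the union of the balls $B(m,r)$, $|m|\le L$, with $r$ small. Their images have radius $r'\sim r^{1-\gamma}$. Choose $L$ by $L^{d-\beta}(r')^\beta=1$. The uniform probability measure on $g(E)$ gives mass at most $C(\tau/L)^\beta$ to each ball of radius $\tau$, so $\Hb(g(E))\gtrsim L^\beta$. But $\Hb(E)\lesssim L^dr^\beta=L^\beta(r/r')^\beta$. Letting $r\to0$, we see that \eqref{condA} fails on the balls $B(0,2L)$ for every $\beta<d$. So $h=g^{-1}$ preserves none of the spaces $X^s_{p,q}(\rd)$.
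\end{example}

\begin{remark}
Theorem~\ref{main} covers $Q_\alpha(\rd)$ for all $0<\alpha<\min(1,d/2)$. In the wider scale we have not treated $s\ge1$, where first order oscillations are not sufficient, nor $\min(p,q)\le1$, where \eqref{FS} is not available.
\end{remark}

\end{document}
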